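\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PF}{\mathcal{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ct}{\operatorname{C}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\AConf}{\operatorname{Conf}^{\,a}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Eliashberg--Thurston theorem in families}
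\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed oriented $3$-manifold that is not a torus bundle, we determine the homotopy classes of plane fields in which the Eliashberg--Thurston approximation theorem holds for all compact families of confoliations without sphere or torus leaves. They are those whose Euler class takes the value $\chi(\Sigma)$ on no connected embedded surface $\Sigma$ of genus at least two. A surface of genus $g$ on which this value is taken yields a counterexample with $2g-1$ parameters. We also construct $3$-parameter families of taut foliations of hyperbolic $3$-manifolds that cannot be approximated by families of contact structures. The obstruction is a signed count of closed leaves. The same count shows that confoliations violate the parametric $h$-principle in every homotopy class on every closed oriented $3$-manifold.
\end{abstract}

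\maketitle

\section{Introduction}

Eliashberg and Thurston \cite{ET} proved that every confoliation of a closed oriented $3$-manifold is a $C^0$-limit of contact structures, except for the foliation of $\NS^2\times\NS^1$ by spheres. The approximating structure need not be unique, since Giroux torsion can appear along a torus leaf, and for this reason the theorem has no unrestricted parametric version \cite{Bowden,Vogel}. Vogel \cite{Vogel} showed that torus leaves are essentially the only source of non-uniqueness. If a confoliation has no closed leaf of genus at most one, and is not a foliation by planes or by cylinders, then all the positive contact structures $C^0$-close to it are isotopic. Their isotopy class is then constant along paths of such confoliations. This kind of invariance was used in \cite{Bowden,Vogel} to distinguish components of spaces of taut foliations.

To study higher homotopy groups in the same way, one needs to approximate families with any number of parameters. Call a confoliation \emph{atoral} if it has no closed leaf of genus at most one. To our knowledge, the following has been open.

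\begin{problem}\label{problem}
Can every compact family of atoral confoliations, or at least of atoral foliations, be approximated by a family of contact structures? Is the inclusion of contact structures into atoral confoliations a weak homotopy equivalence?
\end{problem}

We show that the answer to these questions is negative in general. Except on torus bundles, we also identify the homotopy classes of plane fields in which the answer for confoliations is positive. The new phenomenon is that a closed leaf of genus $g$ can be unavoidable in a family with $2g-1$ parameters. The behavior of torus leaves along paths is the case $g=1$.

\subsection{Main results}

From now on, $M$ is a closed, connected and oriented $3$-manifold. Plane fields are smooth and co-oriented. A \emph{confoliation} is a plane field $\ker\alpha$ with $\alpha\wedge d\alpha\geq 0$, and contact structures are positive unless we say otherwise. A \emph{closed leaf} is a closed connected embedded surface tangent to the plane field, and oriented by it.

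\subsubsection{Families of confoliations}

Let $\PF(M;\eta)$ be the space of plane fields homotopic to a given plane field $\eta$, with the $C^\infty$-topology. Its subspaces of contact structures, atoral confoliations and confoliations are written
\[ \Ct(M;\eta)\subseteq \AConf(M;\eta)\subseteq \Conf(M;\eta). \]
A continuous family of plane fields $\xi_k$, with $k$ in a compact metric space, is \emph{approximable} if it is a uniform $C^0$-limit of continuous families of contact structures.

\begin{definition}
A closed, connected, oriented and embedded surface $\Sigma\subseteq M$ is \emph{extremal} for $\eta$ if $e(\eta)[\Sigma]=\chi(\Sigma)$.
\end{definition}

Closed leaves are extremal, and so are null-homologous tori. An extremal surface may be compressible.

\begin{theorem}\label{thm:main}
Assume that $M$ is not a torus bundle over the circle. The following are equivalent.
\begin{itemize}
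\item[(i)] No surface of genus at least two is extremal for $\eta$.
\item[(ii)] Every compact family in $\AConf(M;\eta)$ is approximable.
\item[(iii)] The inclusion $\Ct(M;\eta)\hookrightarrow\AConf(M;\eta)$ is a weak homotopy equivalence.
\end{itemize}
Moreover, for any $M$, if $\eta$ has an extremal surface of genus $g\geq 2$, then {\rm(ii)} fails for a family over $\D^{2g-1}$, and the inclusion in {\rm(iii)} is not surjective on $\pi_{2g-1}$ for some base point.
\end{theorem}

\begin{remark}
The Euler class is even, and trivial handles can be added to any surface. Hence (i) says that the Thurston--Bennequin inequality $|e(\eta)[\Sigma]|\leq\max(0,-\chi(\Sigma))$ holds \emph{strictly} for every connected $\Sigma$ with $e(\eta)[\Sigma]\neq0$. This is the case if $e(\eta)$ is torsion. That (i) implies (ii) and (iii) follows from the linear deformations of \cite{ET}. The new content of the theorem is the converse.
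\end{remark}

\subsubsection{Families of taut foliations}

The obstruction is already present for integrable plane fields.

\begin{theorem}\label{thm:foliations}
Suppose that $M$ carries an atoral foliation with a closed leaf of genus $g$. Then there is a smooth family of atoral, hence taut, foliations of $M$, parametrized by $\D^{2g-1}$, that is not approximable.
\end{theorem}

For example, every genus two surface bundle over the circle carries such a family with three parameters. The proof rules out approximations of either sign, even those that are only $C^0$-continuous in the parameter.

\begin{remark}
We do not prove that $2g-1$ is the least possible number of parameters. In particular, we do not know whether there is a counterexample with two parameters.
\end{remark}

\subsection{Applications}

\subsubsection{Hyperbolic $3$-manifolds}

Here Problem \ref{problem} also has a complete answer for foliations.

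\begin{corollary}\label{cor:hyperbolic}
Let $M$ be hyperbolic. Every compact family of taut foliations of $M$ is approximable if and only if $b_1(M)=0$.
\end{corollary}

\subsubsection{The $h$-principle for confoliations}

Overtwisted contact structures are flexible \cite{Eliashberg}, and so are foliations with Reeb components \cite{Eynard}. A full Lutz twist can moreover be realized by a path of confoliations. One might therefore expect a parametric $h$-principle for confoliations. It fails in every homotopy class, and discarding torus leaves does not restore it.

\begin{theorem}\label{thm:hprinciple}
Let $\eta$ be any plane field on $M$.
\begin{itemize}
\item[(i)] For some overtwisted base point, the kernel of $\pi_1\Conf(M;\eta)\to\pi_1\PF(M;\eta)$ contains an element of infinite order.
\item[(ii)] If $\eta$ has an extremal surface of genus $g\geq2$, the same holds for the kernel of $\pi_{2g-1}\AConf(M;\eta)\to\pi_{2g-1}\PF(M;\eta)$.
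\end{itemize}
\end{theorem}

\subsection{Outline}

Section \ref{sec:linear} collects the results that we quote and treats confoliations without closed leaves. Section \ref{sec:holonomy} contains an elementary obstruction to approximation and two local models to which it applies. In Section \ref{sec:count} we define a homotopy invariant count of closed leaves. Theorems \ref{thm:main} and \ref{thm:foliations} are proved in Section \ref{sec:proofs}, and the applications in Section \ref{sec:applications}.

\section{Confoliations without closed leaves}\label{sec:linear}

The material of this section is known, and we put it in the form that we need.

\subsection{Overtwisted contact structures and minimal sets}

\begin{theorem}[Eliashberg \cite{Eliashberg}, see also \cite{BEM}]\label{thm:OT}\hfill
\begin{itemize}
\item[(i)] A plane field that is contact near a compact codimension zero submanifold $V\neq M$ is homotopic, relative to $V$, to a contact structure with an overtwisted disk in $M\setminus V$.
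\item[(ii)] Fix the germ of an overtwisted disk $\Delta\subseteq M$. The space of contact structures with this germ is weakly equivalent, by inclusion, to the space of plane fields with this germ.
\end{itemize}
\end{theorem}

Given a confoliation $\xi=\ker\alpha$, let $I(\xi)$ be the zero set of $\alpha\wedge d\alpha$. A subset of $M$ is \emph{saturated} if it contains every Legendrian arc that meets it. The next statement combines theorems of Sacksteder \cite{Sacksteder} and Ghys. See \cite[Section 1.2 and Chapter 2]{ET} and \cite{Vogel}, where they are applied to confoliations.

\begin{theorem}\label{thm:minimal}
A non-empty closed saturated subset $X\subseteq I(\xi)$ is a union of leaves, and one of the following holds.
\begin{itemize}
\item[(i)] $X$ contains a closed leaf.
\item[(ii)] Some leaf in $X$ contains a simple closed curve with non-trivial linear holonomy.
\item[(iii)] $\xi$ is a foliation without holonomy, and it is a $C^0$-limit of fibrations over $\NS^1$.
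\end{itemize}
\end{theorem}

\subsection{Linear deformations}

For $1$-forms $\alpha$ and $\beta$, set $\langle\alpha,\beta\rangle=\alpha\wedge d\beta+\beta\wedge d\alpha$. Since $\langle f\alpha,f\beta\rangle=f^2\langle\alpha,\beta\rangle$, we are free to rescale $\alpha$ in local computations. The following argument is due to Eliashberg and Thurston \cite[Chapter 2]{ET}.

\begin{proposition}\label{prop:linear}
Let $\xi=\ker\alpha$ be a confoliation without closed leaves that is not homotopic, as a plane field, to a fibration over $\NS^1$. Then there is a $1$-form $\beta$ with $\langle\alpha,\beta\rangle>0$ on $I(\xi)$.
\end{proposition}

\begin{proof}
Say that $\beta$ is \emph{admissible} if $\langle\alpha,\beta\rangle\geq0$ on $I(\xi)$. Let $O$ be the open set formed by $M\setminus I(\xi)$ and the points at which $\langle\alpha,\beta\rangle>0$ for some admissible $\beta$. Sums of admissible forms are admissible, so by compactness it suffices to show that $O=M$.

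First, $O$ is saturated. Let an embedded Legendrian arc join $p\in O$ to $q$. Near the arc there are oriented coordinates in which it is parallel to $\partial_x$ and $\alpha=dz+a\,dy$. Then
\[ \langle\alpha,b\,dy\rangle=\partial_xb\;dx\wedge dy\wedge dz. \]
Choose $b$ with compact support such that $\partial_xb(q)>0$, and $\partial_xb\geq0$ outside a small neighborhood of $p$. If $p\notin I(\xi)$, then $b\,dy$ is admissible. Otherwise it becomes admissible after adding a large multiple of an admissible form that is positive at $p$. In both cases $q\in O$.

Suppose that $X=M\setminus O$ is non-empty. By Theorem \ref{thm:minimal} it contains a simple closed leafwise curve with non-trivial linear holonomy. Take coordinates $(x,y,z)$ with $y\in\NS^1$ in which the curve is $\{x=z=0\}$, the annulus $\{z=0\}$ lies in its leaf, and $\alpha=dz+a\,dy$. After multiplying $z$ by a positive function of $y$, the function $\partial_za$ is a non-zero constant along the curve. Let $b=b_1(x)b_2(z)$ be a product of non-negative bump functions with small supports and $zb_2'\leq0$. Since $a$ vanishes on $\{z=0\}$, the form
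\[ \langle\alpha,b\,dx\rangle=(a\,\partial_zb-b\,\partial_za)\,dx\wedge dy\wedge dz \]
does not change sign, and it is non-zero along the curve. Thus one of $\pm b\,dx$ shows that the curve lies in $O$, a contradiction.
\end{proof}

\section{The holonomy obstruction}\label{sec:holonomy}

In this section $\Sigma$ is a closed, connected and oriented surface of genus $g\geq1$. We work with forms $\alpha=dz+\mu$ on $\Sigma\times\R$, where $\mu$ is a $1$-form on $\Sigma$ depending on $z$. A prime denotes the derivative in $z$. We have
\begin{equation}\label{eq:curvature}
\alpha\wedge d\alpha=dz\wedge(d_\Sigma\mu+\mu'\wedge\mu).
\end{equation}

\subsection{The degree of the displacement map}

The persistence of compact leaves under deformations of a foliation is governed by the displacement of their holonomy; see for instance \cite{BH}. We apply the same idea to contact structures.

\begin{proposition}\label{prop:degree}
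Let $K$ be a compact oriented manifold of dimension $2g-1$. Let $\lambda_{u,z}$ be closed $1$-forms on $\Sigma$, depending smoothly on $(u,z)\in K\times[-2,2]$. Assume that
\[ \Phi\colon K\times[-1,1]\to H^1(\Sigma;\R),\qquad \Phi(u,z)=[\lambda_{u,z}], \]
has no zeros on the boundary and has non-zero degree over $0$. Then there is $c>0$ with the following property. For $0<\eps\leq c$ there is no $C^0$-continuous family of positive or negative contact forms $dz+\mu_u$ on $\Sigma\times[-2,2]$ with
\[ \|\mu_u-\eps\lambda_u\|_{C^0}\leq c\,\eps\quad\text{for all }u\in K. \]
\end{proposition}

\begin{proof}
Present $\Sigma$ by a local diffeomorphism $\pi\colon P\to\Sigma$ from a convex $4g$-gon $P\subseteq\R^2$ with a vertex at the origin. For $g\geq2$, use a fundamental polygon in the Klein model. The sides of $P$ project to loops $\ell_1,\dots,\ell_{2g}$ based at $x_0=\pi(0)$ and to their inverses. Periods along these loops identify $H^1(\Sigma;\R)$ with $\R^{2g}$. Parametrize $\partial P$ by $p\colon[0,1]\to\R^2$ with $p(0)=p(1)=0$, and put $\gamma_s(t)=\pi(sp(t))$ for $s\in[0,1]$.

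Suppose that the family exists. The loops $\ell_j$ and $\gamma_s$ have bounded length. So, for $c$ small, their Legendrian lifts starting at $(x_0,z)$, $|z|\leq1$, are defined and stay within $O(\eps)$ of the level $z$. Let $z+\delta_j(u,z)$ be the final height of the lift of $\ell_j$. The lifts are unique, hence $\delta=(\delta_1,\dots,\delta_{2g})$ is continuous. Integrating $dz=-\mu_u$ gives
\[ |\eps^{-1}\delta+\Phi|\leq C(c+\eps), \]
where $C$ depends only on $\lambda$ and the loops. For $c$ small, $\delta$ has non-zero degree, so it vanishes at some $(u,z_0)$. For this $u$, the lifts of all the $\ell_j$ at $(x_0,z_0)$ are closed. Therefore so is the lift of $\gamma_1$.

This is impossible for a contact form $\alpha=dz+\mu_u$, by the curvature computation of \cite[Section 1.3]{ET}. Let $\Gamma(s,t)$ be the lift of $\gamma_s$ starting at $(x_0,z_0)$, and write $\partial_s\Gamma=y\,\partial_z+Y$ with $Y\in\ker\alpha$. Since $\alpha(\partial_t\Gamma)=0$,
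\[ \partial_ty=d\alpha(\partial_t\Gamma,\partial_s\Gamma)=y\,d\alpha(\partial_t\Gamma,\partial_z)+d\alpha(\partial_t\Gamma,Y),\qquad y(s,0)=0. \]
The last term is the Jacobian of $(s,t)\mapsto sp(t)$ multiplied by a function of constant strict sign. By convexity it does not change sign, and for $s>0$ it is not identically zero in $t$. Hence $y(s,1)$ has a constant strict sign for $s>0$. But $y(s,1)$ is the derivative in $s$ of the final height of the lift of $\gamma_s$, and $\gamma_0$ is constant. So the lift of $\gamma_1$ is not closed.
\end{proof}

\subsection{A family of foliations}

\begin{lemma}\label{lem:flat}
For $K=\NS^1\times\D^{2g-2}$ there are forms $\lambda_{u,z}$ as in Proposition \ref{prop:degree}, smooth for $z\in\R$ and zero for $|z|\geq2$, such that $dz+\eps\lambda_u$ is integrable for every $\eps\in\R$.
\end{lemma}

\begin{proof}
Choose disjoint one-holed tori $T_1,\dots,T_g\subseteq\Sigma$. For $w\in\CC$, choose closed $1$-forms $\theta_j(w)$ supported in $T_j$ and $\R$-linear in $w$, such that $(w_1,\dots,w_g)\mapsto\sum_j[\theta_j(w_j)]$ identifies $\CC^g$ with $H^1(\Sigma;\R)$. Let $\rho_-\geq0$ be a smooth function supported in $[-2,0]$ with $\rho_-'<0$ on $[-1,0)$, and set $\rho_+(z)=\rho_-(-z)$. Let $\rho$ be supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For $u=(w_1,\dots,w_g)\in\NS^1\times\CC^{g-1}$, define
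\[ \lambda_{u,z}=\rho_-(z)\,\theta_1(w_1)+\rho_+(z)\,\theta_1(1)+\rho(z)\sum_{j\geq2}\theta_j(w_j). \]
The $T_j$ are disjoint and $\rho_-'\rho_+=\rho_+'\rho_-=0$. Thus $\lambda'\wedge\lambda=0$, and \eqref{eq:curvature} gives integrability.

On $K\times[-1,1]$ we have $\Phi=(\rho_-(z)w_1+\rho_+(z),w_2,\dots,w_g)$, which does not vanish on the boundary. For small $r>0$, the point $(-r,0,\dots,0)$ has exactly one preimage. It is given by $u=(-1,0,\dots,0)$ and $\rho_-(z)=r$, and it is a regular point. So the degree is $\pm1$.
\end{proof}

\subsection{A family of confoliations}

The next family is contact over the boundary of the parameter space. It is a variation on the second order perturbation of a fibration in \cite{ET}. Fix a metric on $\Sigma$ with area form $\omega$ of total area one, and let $*$ be its Hodge star. Put $Q=\D^{2g-1}\times[-1,1]$, and let $B\subseteq Q$ be the closed ball of radius $1/4$ about the origin.

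\begin{lemma}\label{lem:model}
There is a smooth family of confoliation forms $\alpha_u=dz+\mu_{u,z}$ on $\Sigma\times[-3,3]$, $u\in\D^{2g-1}$, with the following properties.
\begin{itemize}
\item[(i)] If $(u,z)\in B$ then $\mu_{u,z}=0$. Otherwise $\alpha_u$ is contact along $\Sigma\times\{z\}$.
\item[(ii)] For $|z|\geq1$, the form $\alpha_u$ does not depend on $u$.
\item[(iii)] Each $*\mu_{u,z}$ is closed. The map $Q\to H^1(\Sigma;\R)$, $(u,z)\mapsto[*\mu_{u,z}]$, vanishes exactly on $B$ and has degree $\pm1$.
\item[(iv)] The family $\ker\alpha_u$ is not approximable on $\Sigma\times[-2,2]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S\cong\NS^{2g-1}$ be the $L^2$-unit sphere of the space of harmonic $1$-forms. Choose a smooth map $\sigma\colon(\D^{2g-1}\times[-3,3])\setminus\{0\}\to S$ that is constant on $\{z\geq1\}$ and on $\{z\leq-1\}$, and has degree one on $\partial Q$. Choose a smooth function $\rho(u,z)\geq0$ that vanishes exactly on $B$ and equals $1$ outside the ball of radius $1/2$. All estimates below are on the closure of the complement of $B$, which is compact. Set
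\[ \beta=\cos(Nz)\,\sigma-\sin(Nz)\,{*\sigma},\qquad w=\int_\Sigma\beta'\wedge\beta. \]
The form $\beta'+N{*\beta}$ has the same norm as $\sigma'$. Hence $w\geq N-\|\sigma'\|$, and we fix $N$ so that $w\geq1$. Let $\psi$ be the function of mean zero on $\Sigma$ with
\[ d_\Sigma{*d_\Sigma\psi}=w\,\omega-\beta'\wedge\beta. \]
Define $\mu=\eps\rho\,\nu$, where $\nu=\beta+\eps\rho\,{*d_\Sigma\psi}$, and extend $\mu$ by zero over $B$. Since $\nu\wedge\nu=0$, we have $\mu'\wedge\mu=\eps^2\rho^2\,\nu'\wedge\nu$. Therefore
\[ d_\Sigma\mu+\mu'\wedge\mu=\eps^2\rho^2\big(w\,\omega+O(\eps)\big). \]
By \eqref{eq:curvature}, this gives confoliations satisfying (i) when $\eps$ is small. Property (ii) holds by construction. The form $*\mu=\eps\rho\,{*\beta}-\eps^2\rho^2d_\Sigma\psi$ is closed, with class $\eps\rho[*\beta]$. Letting $N$ decrease to $0$ is a homotopy from $\beta|_{\partial Q}$ to $\sigma|_{\partial Q}$ in $S$, and (iii) follows.

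Finally, apply Proposition \ref{prop:degree} to $\lambda=\rho\beta$. For $\eps$ small we have $\|\mu-\eps\lambda\|_{C^0}=O(\eps^2)\leq c\eps/2$. Every plane field $C^0$-close enough to $\ker\alpha_u$ is then the kernel of a form as in that proposition. This proves (iv).
\end{proof}

\section{Counting closed leaves}\label{sec:count}

The degree of Section \ref{sec:holonomy} is defined only near a given surface. We now construct a global version. Fix a class $A\in H_2(M;\Z)$ with $e(\eta)[A]=2-2g$, where $g\geq1$. Closed leaves in the class $A$ have genus $g$. Set
\[ \X=\begin{cases}\Conf(M;\eta)&\text{if }A=0,\\ \AConf(M;\eta)&\text{if }A\neq0.\end{cases} \]
Let $\mathcal S$ be the space of closed, connected, oriented and embedded surfaces in $M$, with the $C^\infty$-topology. For a compact family $\xi_k\in\X$, $k\in K$, define
\[ Z=\{(k,L)\in K\times\mathcal S: L\text{ is a closed leaf of }\xi_k\text{ and }[L]=A\}. \]

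\subsection{Compactness}

A \emph{positive transversal} of $\ker\alpha$ is a piecewise smooth path on which $\alpha$ is positive. For foliations, the next lemma is due to Goodman \cite{Goodman}.

\begin{lemma}\label{lem:transversals}
If $\xi$ is atoral, any two points of $M$ are joined by a positive transversal.
\end{lemma}

\begin{proof}
Let $W$ be the open set of endpoints of positive transversals starting at a given point. A positive transversal starting in $\overline W$ ends in $W$. Let $q\in\partial W$, and take coordinates $(x,z)\in\R^2\times\R$ centered at $q$ with $\alpha_q=dz$. Given $r>0$, all segments with $\Delta z>r|\Delta x|$ in a small enough neighborhood of $q$ are positive transversals. So, at each point of $\partial W$ near $q$, the upper cone of slope $r$ lies locally in $W$ and the lower cone misses $\overline W$. It follows that $W$ is locally the region above a Lipschitz graph, which is differentiable at $q$ with tangent plane $\xi_q$.

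Hence $\partial W$ is a finite union of closed leaves. A vector field positively transverse to $\xi$ points into $W$ along all of them, so $\chi(\partial W)=2\chi(\overline W)=0$. All closed leaves of $\xi$ have negative Euler characteristic. Thus $\partial W=\emptyset$ and $W=M$.
\end{proof}

\begin{lemma}\label{lem:compact}
The space $Z$ is compact.
\end{lemma}

\begin{proof}
Let $(k_j,L_j)\in Z$ with $k_j\to k$. Choose finitely many boxes $D\times[-1,1]$, with $D$ a disk, whose vertical segments are positive transversals of $\xi_k$, and such that the interiors of the smaller boxes $D\times[-\frac12,\frac12]$ cover $M$. Take the disks so small that, for $j$ large, every point of $L_j$ in a smaller box lies on a sheet of $L_j$ that is a graph over $D$.

The number of sheets in a box is bounded independently of $j$. If $A=0$, then $L_j$ separates $M$, and a positive transversal meets it at most once. If $A\neq0$, Lemma \ref{lem:transversals} extends the central segment of the box to a closed positive transversal $\gamma$ of $\xi_k$. It remains positive for $\xi_{k_j}$ when $j$ is large, so there are at most $\gamma\cdot A$ sheets.

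In a box, write $\xi_{k_j}=\ker(dz+\mu_j)$. The sheets are graphs of solutions of $df=-\mu_j(x,f)$, so they are bounded in $C^\infty$. After passing to a subsequence, all of them converge smoothly to integral graphs of $\xi_k$. Two integral graphs over $D$ that meet are equal, by uniqueness of the lifts of segments. Therefore $L_j$ converges in the Hausdorff sense to a closed leaf $L$ of $\xi_k$.

For $j$ large, $L_j$ lies in a tubular neighborhood $L\times(-1,1)$ and is transverse to its fibers, so it covers $L$. The highest points of $L_j$ in the fibers form a component of this covering. As $L_j$ is connected, it is a single graph, and $L_j\to L$ in $\mathcal S$.
\end{proof}

\subsection{Balanced surfaces}

Being a leaf is an overdetermined condition. We split it into an elliptic equation and $2g$ scalar equations. This is similar to the use of harmonic forms to correct the index of holomorphic curves in \cite{ACH}.

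Fix a Riemannian metric on $M$ and a continuous family of defining forms $\alpha_k$. Let $n_k$ be the vector field orthogonal to $\xi_k$ with $\alpha_k(n_k)=1$, and put $\tau_k=\iota_{n_k}d\alpha_k$. Each $S\in\mathcal S$ has the Hodge star $*$ of its induced metric.

\begin{definition}
A pair $(k,S)\in K\times\mathcal S$ is \emph{balanced} if $n_k$ is positively transverse to $S$ and the form $*(\alpha_k|_S)$ is closed. In that case we set
\[ \Theta(k,S)=[*(\alpha_k|_S)]\in H^1(S;\R). \]
\end{definition}

We will use the following case of Hopf's maximum principle, where $\Delta$ is the divergence of the gradient. A function $h$ on a closed connected surface such that $\Delta h+dh(V)\geq0$ for some vector field $V$ is constant.

\begin{lemma}\label{lem:zeros}
A balanced pair satisfies $\Theta(k,S)=0$ if and only if $S$ is a closed leaf of $\xi_k$.
\end{lemma}

\begin{proof}
If $S$ is a leaf, then $\alpha_k|_S=0$. Conversely, if $\Theta(k,S)=0$, then $\alpha_k|_S=*dh$ for some function $h$. Restrict to $S$ the identity
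\[ d\alpha_k-\alpha_k\wedge\tau_k=\iota_{n_k}(\alpha_k\wedge d\alpha_k). \]
The right hand side is non-negative on $S$, because $\xi_k$ is a confoliation and $n_k$ is positively transverse to $S$. Thus $d{*dh}-{*dh}\wedge\tau_k\geq0$. So $h$ is constant and $\alpha_k|_S=0$.
\end{proof}

\begin{lemma}\label{lem:chart}
Let $(k_0,L)\in Z$. For $S$ near $L$, let $v(S)$ be the signed volume between $L$ and $S$. Then $(k,S)\mapsto(k,v(S))$ is a homeomorphism from a neighborhood of $(k_0,L)$ in the space of balanced pairs onto a neighborhood of $(k_0,0)$ in $K\times\R$.
\end{lemma}

\begin{proof}
Use the flow of $n=n_{k_0}$ to write the surfaces near $L$ as graphs $S_f$ of functions $f$ on $L$. Let $G(k,f)$ be the pull-back to $L$ of $d{*(\alpha_k|_{S_f})}$. This maps small functions of Sobolev class $W^{4,2}$ to $2$-forms of class $W^{2,2}$ with integral zero. The map is smooth in $f$, and both $G$ and its derivative in $f$ are continuous in $(k,f)$. Since $\alpha_{k_0}|_L=0$, the variation of the Hodge star does not contribute to the derivative at $(k_0,0)$. By Cartan's formula, this derivative is
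\[ Df=d{*(df+f\tau)},\qquad\tau=\tau_{k_0}|_L. \]

We analyze $D$ as in Gauduchon's theorem \cite{Gauduchon}. Identifying $2$-forms with functions, $D$ is elliptic of index zero, with adjoint $D^*h=\Delta h-dh(\tau^\sharp)$. By the maximum principle, $\ker D^*$ consists of the constants. So $D$ maps onto the $2$-forms of integral zero, and $\ker D$ is spanned by one function $f_0$. If $f_0$ changed sign, it would be orthogonal to a positive function. That function would be of the form $D^*h$, contradicting the maximum principle. Hence
\[ dv(f_0)=\int_Lf_0\,|n|\neq0. \]
Therefore $(D,dv)$ is an isomorphism, and the inverse function theorem with a continuous parameter applies to $(G,v)$. The equation $G=0$ is elliptic near $(k_0,0)$. So its solutions are smooth and depend continuously on $(k,v)$ in the $C^\infty$-topology.
\end{proof}

\subsection{The invariant}

Let $K$ now be a compact oriented manifold, possibly with boundary. Let $E$ be a union of open neighborhoods as in Lemma \ref{lem:chart} that covers $Z$. The volume coordinates of two charts differ by a locally constant function. So $E$ is an oriented manifold of dimension $\dim K+1$, and its boundary is the part lying over $\partial K$.

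The spaces $H^1(S;\R)$ form a vector bundle of rank $2g$ over $E$, oriented by the cup product, and $\Theta$ is a continuous section of it. By Lemmas \ref{lem:zeros} and \ref{lem:compact}, the zero set of $\Theta$ is the compact set $Z$.

If $K$ is closed of dimension $2g-1$, define $N_A$ to be the algebraic number of zeros of $\Theta$. That is, $N_A$ is the value on the fundamental class of the pull-back of the Thom class to $H^{2g}(E,E\setminus Z)$. By excision it does not depend on $E$.

\begin{proposition}\label{prop:count}
For every base point, $N_A$ defines a homomorphism $\pi_{2g-1}\X\to\Z$. It vanishes on spheres of contact structures.
\end{proposition}

\begin{proof}
Suppose that a family over $K$ extends in $\X$ over a compact oriented manifold $K'$ with $\partial K'=K$. The defining forms extend too, since they are unique up to positive factors. Then $\Theta$ extends to a section with compact zero set over an oriented manifold $E'$, and we may take $E=\partial E'$. Hence $N_A=0$.

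So $N_A$ is independent of the defining forms and invariant under oriented bordism in $\X$. It is additive under disjoint unions, and thus gives a homomorphism on homotopy groups. For a family of contact structures, $Z$ is empty.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We begin by implanting the family of Lemma \ref{lem:model} in $M$ and closing it up to a sphere.

\begin{proposition}\label{prop:sphere}
Let $\Sigma$ be an extremal surface for $\eta$ of genus $g\geq1$, and let $A=[\Sigma]$. If $g=1$, assume that $A=0$. For a suitable metric on $M$, there is a map $F\colon\NS^{2g-1}\to\X$, based at an overtwisted contact structure, such that
\begin{itemize}
\item[(i)] $N_A(F)=\pm1$,
\item[(ii)] $F$ is null-homotopic in $\PF(M;\eta)$, and
\item[(iii)] the restriction of $F$ to a hemisphere is not approximable.
\end{itemize}
\end{proposition}

\begin{proof}
Let $V=\Sigma\times[-2,2]$ be a tubular neighborhood of $\Sigma$, and take a metric that is a product near $V$. In a trivialization of $TM$, a plane field along $\Sigma$ is a map $\Sigma\to\NS^2$ whose degree is half its Euler number. As $\Sigma$ is extremal, $\eta|_\Sigma$ is homotopic to $T\Sigma$.

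Let $\alpha_u$ be as in Lemma \ref{lem:model}, and fix $u_0\in\partial\D^{2g-1}$. By the above, $\eta$ is homotopic to a plane field that agrees near $V$ with the contact structure $\ker\alpha_{u_0}$. Theorem \ref{thm:OT}(i) extends $\ker\alpha_{u_0}|_V$ to a contact structure $\xi\in\Ct(M;\eta)$ with an overtwisted disk $\Delta$ disjoint from $V$.

Define $\xi_u$ to be $\ker\alpha_u$ on $V$ and $\xi$ elsewhere. This is a smooth family of confoliations by Lemma \ref{lem:model}(ii). By Lemma \ref{lem:model}(i), it is contact over $\partial\D^{2g-1}$, and its closed leaves are precisely the surfaces $\Sigma\times\{z\}$ with $(u,z)\in B$. In particular $\xi_u\in\X$.

All the $\xi_u$ have the same germ along $\Delta$. By Theorem \ref{thm:OT}(ii), the family $\xi_u$ is homotopic through plane fields, relative to $\partial\D^{2g-1}$, to a family of contact structures. Let $F$ be given by these two families on the two hemispheres. Then (ii) holds, and (iii) follows from Lemma \ref{lem:model}(iv).

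To compute $N_A(F)$, use defining forms that equal $\alpha_u$ on $V$ over the first hemisphere. By Lemma \ref{lem:model}(iii), the pairs $(u,\Sigma\times\{z\})$ are balanced. By Lemma \ref{lem:chart}, there are no other balanced pairs near $Z$. So we may identify $E$ with a neighborhood of $B$ in $Q$, and $\Theta$ with $(u,z)\mapsto[*\mu_{u,z}]$. This map has degree $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\eta$ has an extremal surface of genus $g\geq2$. Then $A\neq0$ and $\X=\AConf(M;\eta)$. Proposition \ref{prop:sphere} gives a non-approximable family over $\D^{2g-1}$. It also gives a class in $\pi_{2g-1}\X$ which, by Proposition \ref{prop:count}, does not come from $\Ct(M;\eta)$. This proves the last assertion, and shows that each of (ii) and (iii) implies (i).

Now assume (i), and let $\xi\in\AConf(M;\eta)$. Closed leaves are extremal, so $\xi$ has none. Suppose that $\xi$ is homotopic to a fibration over $\NS^1$. The components of the fibers are extremal and are not tori, so $M=\NS^2\times\NS^1$. In this case alternative (iii) of Theorem \ref{thm:minimal} still cannot occur for $\xi$, because every foliation of $\NS^2\times\NS^1$ has a closed leaf \cite{Novikov}. Excluding that alternative was the only use of the hypothesis on fibrations in Proposition \ref{prop:linear}. Hence its conclusion holds for every $\xi\in\AConf(M;\eta)$.

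Let $\xi_k=\ker\alpha_k$, $k\in K$, be a compact family in $\AConf(M;\eta)$. The condition that $\langle\alpha_k,\beta\rangle>0$ on $I(\xi_k)$ is open in $k$ and convex in $\beta$. A partition of unity on $K$ therefore gives a continuous family $\beta_k$ satisfying it. We have
\[ (\alpha_k+t\beta_k)\wedge d(\alpha_k+t\beta_k)=\alpha_k\wedge d\alpha_k+t\langle\alpha_k,\beta_k\rangle+t^2\beta_k\wedge d\beta_k. \]
By compactness of $K\times M$, this is positive for all $k$ and all $t$ in some interval $(0,t_0]$. This proves (ii). It also deforms any map of pairs
\[ (\D^m,\partial\D^m)\to(\AConf(M;\eta),\Ct(M;\eta)),\qquad m\geq0, \]
through maps of pairs, into $\Ct(M;\eta)$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:foliations}]
Let $\F$ be an atoral foliation with a closed leaf $\Sigma$ of genus $g$, so that $g\geq2$. We first thicken $\Sigma$ by the flattening trick of Muller and Tsuboi \cite{Tsuboi}. In a tubular neighborhood $\Sigma\times(-1,1)$, write $\F=\ker(dz+z\nu_z)$, where $\nu_z$ is a smooth family of $1$-forms on $\Sigma$. Choose an odd increasing homeomorphism $h$ of $(-1,1)$ that is the identity near the ends, is a diffeomorphism away from $0$, and equals $\exp(-e^{1/s})$ for small $s>0$. The substitution $z=h(s)$ turns $\F$ into
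\[ \ker\Big(ds+\frac{h(s)}{h'(s)}\,\nu_{h(s)}\Big). \]
Near $0$ we have $h/h'=\pm s^2e^{-1/|s|}$. So the new foliation is smooth, and tangent to infinite order to the product foliation along $\Sigma$. Cut $M$ along $\Sigma$ and insert $\Sigma\times[-3,3]$ with its product foliation. The resulting manifold is diffeomorphic to $M$.

Embed $\NS^1\times\CC^{g-1}$ as an open subset of the interior of $\D^{2g-1}$. Let $\kappa$ be a compactly supported function on this subset that equals $1$ on $\NS^1\times\D^{2g-2}$. With $\lambda_u$ as in Lemma \ref{lem:flat}, define $\F_u$ to be $\ker(dz+\eps\kappa(u)\lambda_u)$ on the inserted product, and leave the foliation unchanged elsewhere. This is a smooth family of foliations over $\D^{2g-1}$.

A closed leaf of $\F_u$ either corresponds to a closed leaf of $\F$, or lies in the inserted product and covers $\Sigma$. Hence every $\F_u$ is atoral, and it is taut by Lemma \ref{lem:transversals}. For $\eps>0$ small, Proposition \ref{prop:degree} shows that the subfamily over $\NS^1\times\D^{2g-2}$ is not approximable.
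\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Proof of Corollary \ref{cor:hyperbolic}}

Suppose that $b_1(M)=0$. A closed leaf of a taut foliation meets a closed transversal positively, so it is non-zero in rational homology. Taut foliations of $M$ therefore have no closed leaves, and they are atoral. Every Euler class is torsion, so condition (i) of Theorem \ref{thm:main} holds for every $\eta$. A compact family meets only finitely many homotopy classes of plane fields, and hence it is approximable.

Suppose that $b_1(M)>0$. Since $M$ is irreducible and atoroidal, it contains a connected, homologically non-trivial, norm-minimizing surface $\Sigma$ of genus at least two. By Gabai \cite[Theorem 5.5]{Gabai}, such a surface is a leaf of a taut foliation, which can be taken to be smooth because $\Sigma$ is not a torus. Closed leaves of this foliation are incompressible and are not spheres \cite{Novikov}, so it is atoral. Theorem \ref{thm:foliations} now gives a compact family of taut foliations that is not approximable. \qed

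\subsection{Proof of Theorem \ref{thm:hprinciple}}

For (i), let $\Sigma$ be a torus contained in a ball. It is null-homologous and extremal for every $\eta$, and $\X=\Conf(M;\eta)$. For (ii), let $\Sigma$ be the given surface, so that $\X=\AConf(M;\eta)$. In both cases Proposition \ref{prop:sphere} provides a class in $\pi_{2g-1}\X$ that is trivial in $\pi_{2g-1}\PF(M;\eta)$. The homomorphism of Proposition \ref{prop:count} takes the value $\pm1$ on this class, so it has infinite order. \qed

\end{document}
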